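\documentclass[11pt, oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\mcg}{MCG}
\DeclareMathOperator{\FV}{FV}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fil}{\mathrm{fill}}
\newcommand{\wS}{\widetilde{\Sigma}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand{\phi}{\varphi}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{thmi}{Theorem}
\newtheorem{propi}[thmi]{Proposition}
\newtheorem{cori}[thmi]{Corollary}
\newtheorem{questi}[thmi]{Question}
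\theoremstyle{definition}
\newtheorem{defni}[thmi]{Definition}
\newtheorem{defn}[lemma]{Definition}

\title[Entropy and integral filling volumes]{Entropy of mapping classes and integral simplicial volumes of mapping tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the integral filling volume of a mapping class $\phi$ of a closed hyperbolic surface $\Sigma$ lies between $\ent(\phi)$ and $|\chi(\Sigma)|\ent(\phi)$, up to universal constants, and that both bounds are optimal. For a fixed fibre, the integral simplicial volume of a pseudo-Anosov mapping torus is comparable to the Teichm\"uller translation length of the monodromy. These are integral counterparts of theorems of Kojima--McShane and of Brock.

The lower bound holds in every dimension. If a closed manifold has an undistorted linear fundamental group, for instance a virtually compact special one, then the growth rate of a monodromy on this group is bounded linearly by the number of simplices in any rational fundamental cycle of the mapping torus. The proof uses Poincar\'e duality to exhibit traces of representations as critical values of small polynomial systems.
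\end{abstract}

\maketitle

\section{Introduction}
Bertolotti and Frigerio~\cite{BF1} attached to every mapping class of a closed manifold two numbers, its real and its integral filling volume. They identified the first one with the simplicial volume of the mapping torus. The meaning of the second one has remained less clear. We show here that it measures entropy.

All manifolds are closed, connected and oriented. Let $M$ be a manifold of dimension $n\geq 2$, and let $\mcg(M)$ be the group of orientation preserving self-homotopy equivalences of $M$, up to homotopy. For a singular chain $b$, we write $\|b\|_1$ for the sum of the absolute values of its coefficients, and $\|b\|_0$ for the number of its simplices. Given a boundary $c$ with coefficients in $R\in\{\Z,\R\}$, respectively in a field $\F$, we put
\[
\|c\|_{\fil,R}=\inf_{\partial b=c}\|b\|_1\, ,\qquad \|c\|_{\fil,(\F)}=\min_{\partial b=c}\|b\|_0\ .
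\]
Minimizing the same quantities over fundamental cycles gives the simplicial volume $\|M\|=\|M\|_\R$, the integral simplicial volume $\|M\|_\Z$, and L\"oh's \emph{weightless} simplicial volume $\|M\|_{(\F)}$~\cite{Loh}.

\begin{defni}
Let $f$ represent $\phi\in\mcg(M)$, and let $z$ be a fundamental cycle of $M$ with the appropriate coefficients. The \emph{filling volumes} of $\phi$ are
\[
\FV_R(\phi)=\lim_{m\to\infty}\frac{\|f^m_*z-z\|_{\fil,R}}{m}\, ,\qquad
\FV_{(\F)}(\phi)=\lim_{m\to\infty}\frac{\|f^m_*z-z\|_{\fil,(\F)}}{m}\ .
\]
\end{defni}

The invariants $\FV_\R$ and $\FV_\Z$ are those of~\cite{BF1}, and $\FV_{(\F)}$ is their weightless variant. Both $\FV_\R$ and $\FV_{(\Q)}$ are bounded above by $\FV_\Z$. If $f$ is a homeomorphism with mapping torus $M\rtimes_f S^1$, then by \cite[Theorem 5]{BF1} and \cite[Theorem 3]{BF2}
\begin{equation}\label{known:eq}
\FV_\R(\phi)=\|M\rtimes_f S^1\|\, ,\qquad \FV_\Z(\phi)=\lim_{m\to\infty}\frac{\|M\rtimes_{f^m}S^1\|_\Z}{m}\ .
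\end{equation}

\subsection*{The invariant $\FV_\Z$ on surfaces}
Let $\Sigma$ be a surface of genus at least $2$. The entropy $\ent(\phi)$ of $\phi\in\mcg(\Sigma)$ is the infimum of the topological entropies of its representatives. It equals the translation length of $\phi$ for the Teichm\"uller distance $d_T$ on the Teichm\"uller space $\cT(\Sigma)$~\cite{Bers,FLP}.

By a theorem of Brock~\cite{Brock}, the real filling volume of a pseudo-Anosov class is comparable to its \emph{Weil--Petersson} translation length. Kojima and McShane~\cite{KM} bounded it by a universal multiple of $|\chi(\Sigma)|\ent(\phi)$, but it can stay bounded while the entropy diverges. As for $\FV_\Z$, it is known to vanish exactly on the classes of zero entropy~\cite[Theorem 4]{BF2}. Our first result determines its size.

\begin{thmi}\label{surf:thm}
There is a universal constant $C$ such that, for every surface $\Sigma$ of genus at least $2$ and every $\phi\in\mcg(\Sigma)$,
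\[
C^{-1}\ent(\phi)\ \leq\ \FV_{(\Q)}(\phi)\ \leq\ \FV_\Z(\phi)\ \leq\ C\,|\chi(\Sigma)|\ent(\phi)\ .
\]
In every genus, each of the two resulting bounds on $\FV_\Z$ is attained, up to a universal factor, by a class of positive entropy.
\end{thmi}

Since $\FV_\R\leq\FV_\Z$, the upper bound contains the Kojima--McShane inequality, apart from the value of the constant. There is also a statement which involves no limit over cyclic covers.

\begin{thmi}\label{tori:thm}
There is a universal constant $C$ such that, for every pseudo-Anosov homeomorphism $f$ of a surface $\Sigma$ of genus at least $2$,
\[
C^{-1}\ent(f)\ \leq\ \|\Sigma\rtimes_f S^1\|_{(\Q)}\ \leq\ \|\Sigma\rtimes_f S^1\|_{\Z}\ \leq\ C\,|\chi(\Sigma)|^3\ent(f)\ .
\]
\end{thmi}

Lackenby and Purcell~\cite{LP} proved that, for a fixed fibre, the minimal number of tetrahedra in a triangulation of $\Sigma\rtimes_f S^1$ is comparable to the translation length of $f$ in a word metric on $\mcg(\Sigma)$. Thus real cycles, integral cycles and triangulations correspond, in this order, to the Weil--Petersson metric, the Teichm\"uller metric and the word metric. In fact, the filling norm recovers Teichm\"uller distances, and not only translation lengths.

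\begin{thmi}\label{metric:thm}
Let $z$ be an integral fundamental cycle of $\Sigma$ and let $X\in\cT(\Sigma)$. There is $D>0$ such that, for every orientation preserving homeomorphism $f$ of $\Sigma$, both $\|f_*z-z\|_{\fil,\Z}$ and $\|f_*z-z\|_{\fil,(\Q)}$ lie between
\[
D^{-1}d_T(X,fX)-D\qquad\text{and}\qquad D\, d_T(X,fX)+D\ .
\]
\end{thmi}

\subsection*{A bound on entropy in every dimension}
The lower bounds above are instances of a general inequality. Let $|\cdot|$ be a word length on $\pi_1(M)$, and let $|\gamma|_\infty=\lim_k|\gamma^k|/k$ be the stable length. We write $f_\#$ or $\phi_\#$ for the action on conjugacy classes, and we set
\[
\ent_\pi(\phi)=\sup_{\gamma\in\pi_1(M)}\ \limsup_{m\to\infty}\frac{\log^+|\phi_\#^m(\gamma)|_\infty}{m}\ .
\]
On surfaces $\ent_\pi=\ent$, by Nielsen--Thurston theory~\cite{FLP}.

\begin{defni}
A representation $\rho\colon\Gamma\to\GL_d(\Q)$ of a finitely generated group is \emph{undistorted} if there is $A>0$ such that $|\gamma|\leq A\log\|\rho(\gamma)\|+A$ for every $\gamma\in\Gamma$, where $\|\cdot\|$ is the operator norm on $\R^d$.
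\end{defni}

\begin{thmi}\label{general:thm}
There is a universal constant $\kappa$ with the following property. Let $M$ be an $n$-manifold whose fundamental group has an undistorted representation in $\GL_d(\Q)$. Then, for every $\phi\in\mcg(M)$,
\[
\ent_\pi(\phi)\leq \kappa n^3d^2\,\FV_{(\Q)}(\phi)\leq \kappa n^3d^2\,\FV_{\Z}(\phi)\ .
\]
If moreover $\phi$ is represented by a homeomorphism $f$, and $N$ is a manifold with a map of non-zero degree to $M\rtimes_fS^1$ (for example $N=M\rtimes_f S^1$), then
\[
\ent_\pi(\phi)\leq \kappa n^3d^2\,\|N\|_{(\Q)}\ .
\]
\end{thmi}

No asphericity or smoothness is assumed. The hypothesis holds for many groups.

\begin{cori}\label{special:cor}
If $\pi_1(M)$ is virtually compact special, then there is $C_M>0$ such that $\ent_\pi\leq C_M\FV_{(\Q)}\leq C_M\FV_\Z$ on $\mcg(M)$. If $\pi_1(M)$ is a non-abelian free group or a hyperbolic surface group, then $C_M$ depends only on the dimension of $M$.
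\end{cori}

This applies to right-angled Artin and Coxeter groups and, by~\cite{Agol}, to all cubulated hyperbolic groups.

Two earlier results are close to Theorem~\ref{general:thm}. Bertolotti and Hadziosmanovic~\cite{BH} related $\FV_\Z$ to entropy on tori, through the action on homology. Our bound also sees the classes which act trivially on homology. Liu~\cite{Liu} used Heegaard Floer homology to bound the entropy of the monodromy of a fibred hyperbolic $3$-manifold by the complexity of a Heegaard diagram. A singular cycle provides neither a Heegaard diagram nor a presentation of the fundamental group, and it can be much smaller than any triangulation~\cite[Theorem 1]{BF2}. Our method is different, and rests on the following estimate, which holds for all manifolds and all rational representations.

\begin{thmi}\label{trace:thm}
There is a universal constant $\kappa$ with the following property. Let $z$ be a rational fundamental cycle of an $n$-manifold $M$, let $\rho\colon\pi_1(M)\to\GL_d(\Q)$ be a representation, and let $\gamma\in\pi_1(M)$. There is $B>0$ such that every orientation preserving self-homotopy equivalence $f$ of $M$ satisfies
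\[
\log^+|\tr\rho(f_\#\gamma)|\leq B\exp\left(\kappa n^3d^2\,\|f_*z-z\|_{\fil,(\Q)}\right)\ .
\]
\end{thmi}

Here is the idea. The simplices of a filling of $f_*z-z$ span a finite complex, and flat connections on this complex are the solutions of a small system of quadratic equations. The solution given by $\rho$ need not be isolated, and there is no bound on its size. However, Poincar\'e duality shows that it is a \emph{critical point} of the trace along $f(\gamma)$, and critical values of small systems cannot be too large. Complexes spanned by chains are used by L\"oh~\cite{Loh}, and effective bounds for representation varieties of triangulated manifolds by Kuperberg~\cite{Kup}. The new step is the criticality.

\subsection*{Limits of the results}
Rational coefficients cannot be replaced by coefficients of positive characteristic.

\begin{propi}\label{charp:prop}
On every surface $\Sigma$ of genus at least $2$ there are pseudo-Anosov homeomorphisms $f_k$ such that $\ent(f_k)$ and $\|\Sigma\rtimes_{f_k}S^1\|_{(\Q)}$ tend to infinity, while for each prime $p$ the sequence $\|\Sigma\rtimes_{f_k}S^1\|_{(\F_p)}$ is bounded.
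\end{propi}

In dimension greater than $2$ we only bound filling volumes from below. In particular, we do not address \cite[Question 11]{BF1}, which concerns upper bounds on $\FV_\R$. We also leave the following open.

\begin{questi}
Does $\FV_\Z(\phi)=0$ imply $\ent_\pi(\phi)=0$ without any assumption on $\pi_1(M)$?
\end{questi}

\subsection*{Plan of the paper}
Section~\ref{weightless:sec} collects the basic properties of $\FV_{(\F)}$. In Section~\ref{trace:sec} we prove Theorem~\ref{trace:thm}, and in Section~\ref{entropy:sec} we deduce Theorem~\ref{general:thm} and Corollary~\ref{special:cor}. In Section~\ref{upper:sec} we build efficient integral fillings along paths of hyperbolic metrics. The results on surfaces are then proved in Section~\ref{surf:sec}.

\section{The weightless filling volume}\label{weightless:sec}
Let $\|\cdot\|$ be one of $\|\cdot\|_1$ and $\|\cdot\|_0$, and let $\|\cdot\|_\fil$ be the corresponding filling norm. Both satisfy the triangle inequality, and neither is increased by continuous maps. Set $\nu_z(f)=\|f_*z-z\|_\fil$. As in \cite[Section 2]{BF1}, we have
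\begin{equation}\label{basic:eq}
\begin{gathered}
\nu_z(f\circ f')\leq\nu_z(f)+\nu_z(f')\, ,\qquad |\nu_z(f)-\nu_{z'}(f)|\leq 2\|z-z'\|_\fil\, ,\\
|\nu_z(f)-\nu_z(f')|\leq (n+1)\|z\|\quad\text{if $f$ and $f'$ are homotopic.}
\end{gathered}
\end{equation}
The last inequality comes from the prism operator. By Fekete's Lemma, each of the filling volumes is well defined and satisfies
\begin{equation}\label{fekete:eq}
\FV(\phi)\leq\frac{\nu_z(f)}{m}\qquad\text{whenever $f$ represents $\phi^m$, $m\geq 1$.}
\end{equation}

\begin{lemma}\label{torus:lemma}
Let $\F$ be a field, let $f$ be a homeomorphism representing $\phi\in\mcg(M)$, and let $z$ be a fundamental cycle with coefficients in $\F$, respectively in $\Z$. Then
\begin{align*}
\FV_{(\F)}(\phi)\leq\|M\rtimes_fS^1\|_{(\F)}&\leq (n+1)\|z\|_0+\|f_*z-z\|_{\fil,(\F)}\, ,\\
\|M\rtimes_fS^1\|_{\Z}&\leq (n+1)\|z\|_1+\|f_*z-z\|_{\fil,\Z}\ .
\end{align*}
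\end{lemma}
\begin{proof}
The prism over $z$ and a filling of $f_*z-z$ combine into a fundamental cycle of $E=M\rtimes_fS^1$. This gives the two upper bounds (see \cite[Lemma 3.1]{BF1}).

The manifold $E$ is the quotient of $M\times\R$ by $\tau(x,t)=(f(x),t+1)$, so there is an exact sequence
\[
0\to C_*(M\times\R,\F)\xrightarrow{\ \tau_*-1\ }C_*(M\times\R,\F)\to C_*(E,\F)\to0\ .
\]
Its connecting map $H_{n+1}(E,\F)\to H_n(M\times\R,\F)$ is injective, because $H_{n+1}(M\times\R,\F)=0$. Lift each simplex of a minimal fundamental cycle of $E$. We get a chain $w$ with $\|w\|_0=\|E\|_{(\F)}$ and $\partial w=\tau_*u-u$, where $u$ is a cycle with non-zero homology class. After projecting to $M$ and rescaling, $u$ becomes a fundamental cycle $z'$, and $w$ a filling of $f_*z'-z'$. Now apply~\eqref{fekete:eq}.
\end{proof}

\section{Traces as critical values}\label{trace:sec}
In this section we prove Theorem~\ref{trace:thm}. We need one result from real algebraic geometry.

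\begin{thm}[{\cite[Theorem 2 and Remark 1]{BR}}]\label{BR:thm}
There is a universal constant $\kappa_0$ with the following property. Let $Q$ be an integral polynomial of degree at most $4$ in $m$ variables, whose coefficients have at most $\tau$ binary digits. Then every connected component of the zero set of $Q$ in $\R^m$ meets the ball of radius $2^{\tau 2^{\kappa_0m}}$ centred at the origin.
\end{thm}

\begin{lemma}\label{critical:lemma}
There is a universal constant $\kappa_1$ with the following property. Let $R_1,\dots,R_s$ be polynomials of degree at most $2$ on $\R^k$, and let $y$ be a linear form. Assume that all their coefficients are integers of absolute value at most $H$, where $H\geq 2$. Let $x$ be a common zero of the $R_j$ such that $y$ vanishes on $\bigcap_j\ker d_xR_j$. Then
\[
\log^+|y(x)|\leq e^{\kappa_1(k+s)}\log H\ .
\]
\end{lemma}
\begin{proof}
Consider the real algebraic set
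\[
W=\Big\{(v,\lambda)\in\R^k\times\R^s\ \Big|\ R_1(v)=\dots=R_s(v)=0,\ \ y=\sum_j\lambda_j\,d_vR_j\Big\}\ .
\]
By linear algebra, $(x,\lambda)\in W$ for some $\lambda$. Along a $C^1$ path $(v(t),\lambda(t))$ in $W$ we have
\[
\frac{d}{dt}\,y(v(t))=\sum_j\lambda_j(t)\,\frac{d}{dt}R_j(v(t))=0\ .
\]
Two points in the same component of $W$ are joined by a continuous semialgebraic path, which is $C^1$ outside a finite set. Hence $y$ is constant on each component of $W$.

The set $W$ is defined by $m=k+s$ equations of degree at most $2$ in $m$ variables, with integral coefficients bounded by $2H$. The sum of their squares has degree at most $4$ and coefficients bounded by $24mH^2$. By Theorem~\ref{BR:thm}, the component of $(x,\lambda)$ contains a point $(v,\lambda')$ with $\log^+|v|\leq 2^{\kappa_0m}\log(48mH^2)$. Since $|y(x)|=|y(v)|\leq mH|v|$, the lemma follows.
\end{proof}

We now fix $M$, $z$, $\rho$ and $\gamma$ as in Theorem~\ref{trace:thm}. By a \emph{subcomplex} we mean a set of singular simplices of $M$ which is closed under taking faces. We regard it as an abstract $\Delta$-complex with a map to $M$.

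Let $\ell$ be a singular $1$-simplex which is a loop representing $\gamma$. Choose a finite connected subcomplex $Y_0$ which contains $\ell$ and the simplices of $z$, and such that $\pi_1(Y_0)\to\pi_1(M)$ is onto. Since $\pi_1(M)$ is finitely presented, the kernel of this map is normally generated by finitely many elements. Hence the kernel dies in some finite connected subcomplex $Y\supseteq Y_0$. In other words, $\pi_1(Y_0)\to\pi_1(Y)$ factors through a homomorphism
\[
\theta\colon\pi_1(M)\to\pi_1(Y)\ ,
\]
which is a section of $\pi_1(Y)\to\pi_1(M)$. These choices do not depend on $f$.

Join every point of $M$ to the basepoint by a path. Every singular $1$-simplex $e$ then determines an element of $\pi_1(M)$, whose image under $\rho$ we denote by $A^0_e$. For every singular $2$-simplex $\sigma$, with edges $\sigma_{01},\sigma_{12},\sigma_{02}$, we have $A^0_{\sigma_{01}}A^0_{\sigma_{12}}=A^0_{\sigma_{02}}$. Let $\mathfrak g$ be the local system on $M$ whose fibre is the space of real $d\times d$ matrices, on which $e$ acts through conjugation by $A^0_e$. The trace form identifies $\mathfrak g$ with its dual, and we use it to define real valued cup products.

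Let now $f$ be an orientation preserving self-homotopy equivalence of $M$, and let $b$ be a rational chain with
\[
\partial b=f_*z-z\, ,\qquad \|b\|_0=\|f_*z-z\|_{\fil,(\Q)}\ .
\]
Let $P$ be the subcomplex generated by $Y$, by $f\circ Y$ and by the simplices of $b$. Composition with $f$ is a map of $\Delta$-complexes $f\colon Y\to P$.

\begin{lemma}\label{duality:lemma}
Let $\alpha\in C^1(P,\mathfrak g)$ be a cocycle which vanishes on $Y$. Then the restriction of $f^*\alpha$ to $Y_0$ is a coboundary.
\end{lemma}
\begin{proof}
The first cohomology of a connected complex is that of its fundamental group. Pulling back $[f^*\alpha]\in H^1(Y,f^*\mathfrak g)$ by $\theta$, we thus obtain a class $a\in H^1(M,f^*\mathfrak g)$ which agrees with $[f^*\alpha]$ on $Y_0$. It suffices to prove that $a=0$.

Let $\xi\in C^{n-1}(M,\mathfrak g)$ be any singular cocycle. Then $\alpha\cup\xi$ is a real $n$-cocycle on $P$ which vanishes on $Y$. Since $z$ is a cycle in $Y_0$ and $b$ is a chain in $P$,
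\[
\langle a\cup f^*[\xi],[M]\rangle=\langle\alpha\cup\xi,f_*z\rangle=\langle\alpha\cup\xi,z\rangle+\langle\alpha\cup\xi,\partial b\rangle=0\ .
\]
As $f$ is a homotopy equivalence, the classes $f^*[\xi]$ exhaust $H^{n-1}(M,f^*\mathfrak g)$. Poincar\'e duality with local coefficients gives $a=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{trace:thm}]
Assign to each edge $e$ of $P$ an unknown real $d\times d$ matrix $A_e$, and consider the equations
\begin{equation}\label{system:eq}
A_{\sigma_{01}}A_{\sigma_{12}}=A_{\sigma_{02}}\quad(\sigma\text{ a triangle of }P),\qquad A_e=A^0_e\quad(e\text{ an edge of }Y).
\end{equation}
After clearing denominators, they have integral coefficients bounded by a constant $H$ which does not depend on $f$. The family $A^0$ is a solution, and the linear form $y(A)=\tr A_{f\circ\ell}$ satisfies $y(A^0)=\tr\rho(f_\#\gamma)$.

Let $\dot A$ be a solution of the linearization of~\eqref{system:eq} at $A^0$, and put $\alpha(e)=\dot A_e(A^0_e)^{-1}$. The linearized equations say that $\alpha$ vanishes on $Y$ and that
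\[
\alpha(\sigma_{02})=\alpha(\sigma_{01})+A^0_{\sigma_{01}}\,\alpha(\sigma_{12})\,(A^0_{\sigma_{01}})^{-1}\ ,
\]
which is the cocycle condition. Write $G=A^0_{f\circ\ell}$. By Lemma~\ref{duality:lemma}, and because $\ell$ is a loop in $Y_0$, there is a matrix $U$ with $\alpha(f\circ\ell)=GUG^{-1}-U$. Therefore
\[
y(\dot A)=\tr\big(\alpha(f\circ\ell)\,G\big)=\tr(GU-UG)=0\ ,
\]
and Lemma~\ref{critical:lemma} applies.

An $(n+1)$-simplex has $\binom{n+2}{2}+\binom{n+2}{3}\leq 2n^3$ edges and triangles altogether. So the total number of scalar unknowns and equations is at most $2n^3d^2\|b\|_0+c$, where $c$ depends only on $Y$ and $d$. The theorem follows, with $\kappa=2\kappa_1$ and $B=e^{\kappa_1c}\log H$.
\end{proof}

\section{From traces to entropy}\label{entropy:sec}
For an undistorted representation, a bound on traces is a bound on lengths.

\begin{prop}\label{length:prop}
Suppose that $\rho\colon\pi_1(M)\to\GL_d(\Q)$ is undistorted. For every rational fundamental cycle $z$ and every $\gamma\in\pi_1(M)$ there is $B'>0$ such that, for every orientation preserving self-homotopy equivalence $f$,
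\[
|f_\#\gamma|_\infty\leq B'\exp\left(\kappa n^3d^2\,\|f_*z-z\|_{\fil,(\Q)}\right)\ .
\]
\end{prop}
\begin{proof}
Let $\delta\in\pi_1(M)$, and let $r$ be the spectral radius of $\rho(\delta)$. Applying the definition of an undistorted representation to the powers of $\delta$, we get $|\delta|_\infty\leq A\log r$. By Newton's identities, the coefficients of the characteristic polynomial of $\rho(\delta)$ are fixed polynomials in $\tr\rho(\delta),\dots,\tr\rho(\delta^d)$. The number $r$ exceeds the largest of their absolute values by at most $1$. Hence
\[
|\delta|_\infty\leq A'\Big(1+\max_{1\leq j\leq d}\log^+|\tr\rho(\delta^j)|\Big)\ ,
\]
with $A'$ independent of $\delta$. Take $\delta=f_\#\gamma$ and apply Theorem~\ref{trace:thm} to $\gamma,\dots,\gamma^d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general:thm}]
Apply Proposition~\ref{length:prop} to the $m$-th power of a representative of $\phi$, take logarithms, divide by $m$ and let $m\to\infty$. The constant $B'$ disappears, and we obtain the first statement. A map of non-zero degree sends a rational fundamental cycle to a non-zero multiple of a rational fundamental cycle. Thus Lemma~\ref{torus:lemma} gives $\FV_{(\Q)}(\phi)\leq\|M\rtimes_fS^1\|_{(\Q)}\leq\|N\|_{(\Q)}$, which proves the second statement.
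\end{proof}

The next lemma uses a variant of the Tits representation. We include the proof in order to control the dimension.

\begin{lemma}\label{coxeter:lemma}
A right-angled Coxeter group with $r$ generators has an undistorted representation in $\GL_{r+1}(\Z)$.
\end{lemma}
\begin{proof}
Let $s_1,\dots,s_r$ be the generators, and let $J_i$ be the set of indices $j$ such that $s_j$ does not commute with $s_i$. On $\Z^{r+1}$, with coordinates $x_0,\dots,x_r$, let $s_i$ change only the $i$-th coordinate, by
\[
x_i\mapsto 3S_i-x_i\, ,\qquad\text{where } S_i=x_0+\sum_{j\in J_i}x_j\ .
\]
These maps are involutions, and they commute when the generators do. So they define a representation $\rho$.

Apply the letters of a reduced word $w$, one at a time, to the vector $(1,\dots,1)$. We claim that $S_i\geq x_i$ whenever $s_i$ is about to be applied, so that the new value of $x_i$ is at least $2S_i\geq 2x_i$. Suppose that this holds at all the earlier steps. In particular no coordinate has decreased. If $s_i$ has not yet occurred, then $x_i=1\leq S_i$. Otherwise, since $w$ is reduced, some $s_j$ with $j\in J_i$ has been applied after the last occurrence of $s_i$. At that moment $x_j$ became at least $2S_j\geq x_i$, and $x_i$ has not changed since. So $S_i\geq x_j\geq x_i$, as claimed.

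Some generator occurs at least $|w|/r$ times in $w$. Hence the final vector has a coordinate which is at least $2^{|w|/r}$, and $\rho$ is undistorted.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{special:cor}]
An undistorted representation restricts to an undistorted representation of any quasi-isometrically embedded subgroup. It also induces an undistorted representation of any overgroup of finite index, since it is a direct summand of the restriction of the induced representation. The fundamental group of a compact special cube complex embeds quasi-isometrically in a right-angled Artin group~\cite{HW}, which has finite index in a right-angled Coxeter group~\cite{DJ}. So the first statement follows from Lemma~\ref{coxeter:lemma} and Theorem~\ref{general:thm}.

Every finitely generated non-abelian free group has finite index in the free product $\Z/2*\Z/2*\Z/2$, and the group of every surface of genus at least $2$ has finite index in the reflection group of a right-angled hexagon. In these cases we may take $d=4$ and $d=7$, respectively.
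\end{proof}

\section{Efficient fillings on surfaces}\label{upper:sec}
In this section $\Sigma$ is a surface of genus at least $2$, we write $\chi=\chi(\Sigma)$, and $\Gamma$ is the deck group of the universal cover $\wS$. Chains are integral. The letter $C$ denotes a universal positive constant, which may change from line to line.

Our aim is to follow a path of hyperbolic metrics with a sequence of fundamental cycles. In the thick part, one unit of time will cost at most $C|\chi|$ simplices. In a thin collar the cycles may twist a lot, but the twisting can be filled all at once, at a cost proportional to the time for which the collar stays thin.

\subsection*{Filling a twist}
Let $K_m$ be the free abelian group on the $\Gamma$-orbits $[x_0,\dots,x_m]$ of tuples of points of $\wS$, with the usual boundary and $\ell^1$-norm. Taking the vertices of a lift gives a chain map $v\colon C_*(\Sigma,\Z)\to K_*$. Straightening in a fixed auxiliary hyperbolic metric gives a chain map $\str$ in the other direction. The composition $v\circ\str$ is the identity, and $\str\circ v$ is homotopic to the identity through a prism operator. In particular it makes sense to speak of fundamental cycles in $K_2$. A homeomorphism $f$ acts on $K_*$ through any of its lifts, and for every fundamental cycle $z\in K_2$
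\begin{equation}\label{str:eq}
\|f_*\str(z)-\str(z)\|_{\fil,\Z}\leq\|f_*z-z\|_\fil+3\|z\|_1\ .
\end{equation}
From now on we work in $K_*$, with filling norm $\|\cdot\|_\fil$. We write $c\approx c'$ if $c-c'$ is the boundary of a chain of norm at most $C$.

For $a\in\Gamma$ and $x,y\in\wS$ consider the ``annulus''
\[
Q_a(x,y)=[x,ax,ay]-[x,y,ay]\, ,\qquad \partial Q_a(x,y)=[x,ax]-[y,ay]\ .
\]
It does not change if $x$ and $y$ are translated by the same element of the centralizer of $a$. Taking the boundary of $[x,ax,ay,aw]-[x,y,ay,aw]+[x,y,w,aw]$, we find
\begin{equation}\label{add:eq}
Q_a(x,w)\approx Q_a(x,y)+Q_a(y,w)\ .
\end{equation}
Fix $o\in\wS$ and define the cycles $t_a(k)=Q_a(o,a^ko)$, for $k\in\Z$. By~\eqref{add:eq},
\begin{equation}\label{twist:eq}
t_a(k+k')\approx t_a(k)+t_a(k')\, ,\qquad Q_a(x,a^ky)\approx Q_a(x,y)+t_a(k)\ .
\end{equation}

When $k$ is a power of $4$, the following estimate is the key computation of~\cite{BF2}. That $k$ twists cost $\log k$ in Teichm\"uller geometry is well known, see~\cite{DW,Rafi}.

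\begin{lemma}\label{log:lemma}
The cycle $t_a(k)$ is a boundary, and $\|t_a(k)\|_\fil\leq C\log(2+|k|)$.
\end{lemma}
\begin{proof}
Let
\[
q(i,j)=Q_{a^i}(o,a^jo)=[o,a^io,a^{i+j}o]-[o,a^jo,a^{i+j}o]\ ,
\]
so that $t_a(k)=q(1,k)$. We have $q(i,j)=-q(j,i)$, and $q(i,j+j')\approx q(i,j)+q(i,j')$ by~\eqref{add:eq}. In particular $q(i,0)\approx0$ and $t_a(1)=0$.

Let $k\geq1$. For $i\geq 0$ write $k=2^ik_i+r_i$ with $0\leq r_i<2^i$, and put $c_i=q(2^i,k_i)+q(r_i,1)$. If $k_i=2k_{i+1}+\varepsilon$, then $r_{i+1}=r_i+\varepsilon2^i$, and
\[
c_i\approx 2q(2^i,k_{i+1})+\varepsilon\, q(2^i,1)+q(r_i,1)\approx c_{i+1}\ .
\]
Now $c_0\approx q(1,k)$, while $c_i\approx q(k,1)=-q(1,k)$ as soon as $2^i>k$. So $2t_a(k)$ bounds a chain of norm at most $C\log(2+k)$. We conclude because $t_a(2k+1)\approx t_a(2k)\approx 2t_a(k)$ and $t_a(-k)\approx-t_a(k)$.
\end{proof}

\subsection*{Filling in the thick part}
Let $g$ be a hyperbolic metric on $\Sigma$, lifted to $\wS$. If $a\in\Gamma$ has translation length $\ell$ and $x$ is at distance $r$ from its axis, then
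\begin{equation}\label{disp:eq}
\sinh\big(d(x,ax)/2\big)=\sinh(\ell/2)\cosh r\ .
\end{equation}
Hence a lower bound on the injectivity radius $\inj(x)$ gives one on any ball of bounded radius about $x$. We call a tuple \emph{$R$-small} if its points are within distance $R$ of each other and have injectivity radius at least $1/R$. A chain is $R$-small if all its tuples are.

Take a maximal $1$-separated subset of $\Sigma$, and the Delaunay tessellation of its preimage in $\wS$. The cells are convex polygons inscribed in circles of radius at most $1$, and $\Gamma$ permutes them freely. An equivariant barycentric subdivision gives a geodesic triangulation $\Delta$ of $\wS$ whose simplices have ordered vertices. Thus the simplicial chains of $\Delta/\Gamma$ form a subcomplex of $K_*$, whose $2$-cycles are the multiples of a fundamental cycle $z_\Delta$. If $\inj(x)\geq1/R$, then a packing argument bounds the number of simplices of $\Delta$ which meet the ball $B(x,R)$ in terms of $R$ alone.

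We define, equivariantly and in degrees at most $2$, a chain map $F$ from tuples to simplicial chains of $\Delta$. Let $F(x)$ be a vertex of a triangle containing $x$. Let $F(x,y)$ be a shortest edge path from $F(x)$ to $F(y)$ within the union of the triangles which meet the segment from $x$ to $y$. Let $F(x,y,w)$ be the unique finite simplicial $2$-chain bounded by the loop $F\partial(x,y,w)$. Its coefficients are winding numbers, so they are bounded by the number of edges of the loop, and they vanish outside any ball containing the loop. Finally, define $H(\sigma)$ inductively as the cone over the cycle $\sigma-F\sigma-H\partial\sigma$ from the first point of $\sigma$. Then
\[
\partial H+H\partial=\mathrm{id}-F\ .
\]
By construction, $F$ and $H$ send an $R$-small tuple to $R'$-small chains of norm at most $R'$, where $R'$ depends only on $R$.

\begin{lemma}\label{thick:lemma}
If $c\in K_2$ is an $R$-small boundary, then $\|c\|_\fil\leq R'\|c\|_1$.
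\end{lemma}
\begin{proof}
We have $\partial Hc=c-Fc$. So $Fc$ is a null-homologous multiple of $z_\Delta$, that is, $Fc=0$.
\end{proof}

\subsection*{Cycles adapted to a metric}
Choose an orientation for every isotopy class $\alpha$ of essential simple closed curves, and let $a_\alpha\in\Gamma$ represent the oriented class. Let $\cS(g)$ be the set of classes of $g$-length at most $1$. We recall the Collar Theorem \cite[Section 4.1]{Buser}. The set $\cS(g)$ has at most $3|\chi|/2$ elements. A geodesic of length $\ell$ in $\cS(g)$ has an open collar of half-width $w$, where $\sinh w\,\sinh(\ell/2)=1$. These collars are embedded and pairwise disjoint, and the injectivity radius outside them is at least $1/2$.

For $\alpha\in\cS(g)$, consider the $a_\alpha$-invariant lift of the collar. Choose a segment which crosses it orthogonally to the axis, from a point $x_\alpha$ on the right boundary line to a point $y_\alpha$ on the left one, and put $Q_\alpha=Q_{a_\alpha}(x_\alpha,y_\alpha)$. The boundary circles of the collar have length at most $3$, and by~\eqref{disp:eq} the element $a_\alpha$ moves the points of the boundary lines by a distance between $1$ and $2$.

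\begin{lemma}\label{model:lemma}
There is a universal constant $R_0$ such that, for every $g$, there is a fundamental cycle
\[
z=u+\sum_{\alpha\in\cS(g)}Q_\alpha\, ,\qquad\text{where $u$ is $R_0$-small and }\|u\|_1\leq R_0|\chi|\ .
\]
\end{lemma}
\begin{proof}
Let $z=z_\Delta+\sum_\alpha\partial H(Q_\alpha)$. It is a fundamental cycle of the stated form, with
\[
u=\Big(z_\Delta-\sum_\alpha F(Q_\alpha)\Big)-\sum_\alpha H(\partial Q_\alpha)\ .
\]
Each $\partial Q_\alpha$ is $2$-small, so the last sum is $C$-small and has norm at most $C|\chi|$.

We compute $F(Q_\alpha)$ in the annulus $\wS/\langle a_\alpha\rangle$. There it is a finite simplicial chain bounded by the difference of two edge loops. These loops are homotopic to the core, have at most $C$ edges, and lie within distance $C$ of the two boundary circles of the collar. So the coefficients of $F(Q_\alpha)$ are bounded by $C$. Away from the $C$-neighbourhood of these circles, they vanish outside the collar, and they agree with those of $z_\Delta$ inside it. Hence $F(Q_\alpha)$ differs from the part of $z_\Delta$ contained in the collar by a $C$-small chain of norm at most $C$.

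The triangles of $z_\Delta$ which are contained in no collar meet the region where $\inj\geq1/2$. This region is covered by at most $C|\chi|$ unit balls centred in it. So these triangles are $C$-small, and there are at most $C|\chi|$ of them.
\end{proof}

\begin{defn}
A \emph{model} for $g$ is any cycle as in the statement of Lemma~\ref{model:lemma}.
\end{defn}

There is a universal constant $L>1$ with the following property: if $g$ represents $X\in\cT(\Sigma)$ and $d_T(X,X')\leq1$, then $X'$ is represented by a hyperbolic metric $g'$ which is $L$-biLipschitz to $g$. Indeed, the Douady--Earle extension of the boundary map of a quasiconformal homeomorphism of the disc is conformally natural, and it is biLipschitz with a constant depending only on the dilatation~\cite{DE}.

\begin{lemma}\label{step:lemma}
Let $g,g'$ be $L$-biLipschitz hyperbolic metrics, with models $z,z'$. There are integers $k_\alpha$, for $\alpha\in\cS(g)\cap\cS(g')$, such that
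\[
|k_\alpha|\leq C\,\ell_g(\alpha)^{-2}\, ,\qquad\Big\|z'-z-\sum_\alpha t_{a_\alpha}(k_\alpha)\Big\|_\fil\leq C|\chi|\ .
\]
\end{lemma}
\begin{proof}
Distances and smallness refer to $g$, and primes denote the objects attached to $g'$. The chains $u$ and $u'$ are $C$-small. If $\alpha$ belongs to only one of $\cS(g)$ and $\cS(g')$, then its length exceeds $1/L$ in both metrics. Its collar then has bounded width, so the corresponding chain $Q_\alpha$ or $Q'_\alpha$ is $C$-small too.

Let $\alpha\in\cS(g)\cap\cS(g')$. We drop the subscript $\alpha$ and write $\ell=\ell_g(\alpha)$. We claim that $d(x',a^ix)\leq C$ and $d(y',a^jy)\leq C$ for some integers $i,j$. Since $1/L\leq d(x',ax')\leq 2L$, formula~\eqref{disp:eq} shows that the distance from $x'$ to the $g$-axis of $a$ differs from $w$ by at most $C$. So $x'$ is close to one of the orbits $\langle a\rangle x$ and $\langle a\rangle y$. If $\ell\geq1/L$, then $w\leq C$ and $x'$ is close to both. Suppose that $\ell<1/L$. In $\wS/\langle a\rangle$, the closed region to the right of the $g'$-collar is connected and contains the right end of the annulus. Its points have $g$-displacement at least $1/L$, so it misses the $g$-geodesic. Hence $x'$ lies to the right of the $g$-axis, and it is close to $\langle a\rangle x$. The same argument applies to $y'$, and the claim is proved.

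Put $k=j-i$. By \eqref{add:eq} and~\eqref{twist:eq},
\[
Q_a(x',y')\approx Q_a(x,y)+t_a(k)+Q_a(x',a^ix)+Q_a(a^jy,y')\ ,
\]
and the last two terms are $C$-small. The points $x$ and $y$ have the same projection to the axis, so
\[
|k|\,\ell\leq d(x,a^ky)\leq d(x',y')+C\leq 2Lw'+C\leq C/\ell\ .
\]

We have shown that $z'-z-\sum t_{a_\alpha}(k_\alpha)$ differs from a $C$-small cycle $c$ with $\|c\|_1\leq C|\chi|$ by the boundary of a chain of norm at most $C|\chi|$. The cycle $c$ is a boundary, because $z'-z$ and the $t_{a_\alpha}(k_\alpha)$ are. Lemma~\ref{thick:lemma} completes the proof.
\end{proof}

We denote by $\sys$ the length of a shortest closed geodesic.

\begin{prop}\label{path:prop}
Let $g_0,\dots,g_T$, with $T\geq1$, be hyperbolic metrics such that consecutive ones are $L$-biLipschitz. If $z_0,z_T$ are models for $g_0,g_T$, then
\[
\|z_T-z_0\|_\fil\leq C|\chi|\big(T+\log^+(1/\sys(g_0))\big)\ .
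\]
\end{prop}
\begin{proof}
An \emph{excursion} is a pair $(\alpha,I)$, where $I\subseteq\{0,\dots,T\}$ is a maximal non-empty interval such that $\alpha\in\cS(g_i)$ for every $i\in I$. Summing over all the excursions, we have
\begin{equation}\label{exc:eq}
\sum|I|=\sum_{i=0}^T|\cS(g_i)|\leq 3|\chi|T\ .
\end{equation}
Choose models for the intermediate metrics, and apply Lemma~\ref{step:lemma} to each consecutive pair. For an excursion $(\alpha,I)$, let $k_{\alpha,I}$ be the sum of the integers $k_\alpha$ produced by the steps within $I$. By \eqref{twist:eq} and~\eqref{exc:eq},
\[
\Big\|z_T-z_0-\sum t_{a_\alpha}(k_{\alpha,I})\Big\|_\fil\leq C|\chi|T\ .
\]

Put $s_I=\min\{1,\sys(g_0)\}$ if $0\in I$, and $s_I=1$ otherwise. In the second case $\alpha$ has length greater than $1$ just before the excursion. So in both cases its length is at least $s_IL^{-|I|}$ throughout $I$, and $|k_{\alpha,I}|\leq C|I|\,s_I^{-2}L^{2|I|}$. Lemma~\ref{log:lemma} gives
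\[
\|t_{a_\alpha}(k_{\alpha,I})\|_\fil\leq C\big(|I|+\log(1/s_I)\big)\ .
\]
At most $3|\chi|/2$ excursions contain $0$, so we conclude by~\eqref{exc:eq}.
\end{proof}

\begin{cor}\label{upper:cor}
Let $\phi\in\mcg(\Sigma)$ and $X\in\cT(\Sigma)$. Suppose that $\sys(X)>1$ or that $\phi$ is pseudo-Anosov. Then there are a singular integral fundamental cycle $z$ with $\|z\|_1\leq C|\chi|$, and a homeomorphism $f$ representing $\phi$, such that
\[
\|f_*z-z\|_{\fil,\Z}\leq C|\chi|\big(1+d_T(X,\phi X)+\log^+(1/\sys(X))\big)\ .
\]
If $\sys(X)>1$, then $z$ can be chosen independently of $\phi$.
\end{cor}
\begin{proof}
Divide the geodesic from $X$ to $\phi X$ into $T\leq d_T(X,\phi X)+1$ segments of length at most $1$. We get metrics $g_0,\dots,g_T$ as in Proposition~\ref{path:prop}, with $g_T=f_*g_0$ for some diffeomorphism $f$ representing $\phi$. Let $z_0$ be a model for $g_0$. If $\sys(X)>1$, then there are no collars, and $f_*z_0$ is a model for $g_T$. If $\phi$ is pseudo-Anosov, then it has no periodic curve, so we may choose the orientations of the curves to be $\phi$-invariant. Since $Q_{\gamma a\gamma^{-1}}(\gamma x,\gamma y)=Q_a(x,y)$ for every $\gamma\in\Gamma$, the cycle $f_*z_0$ is again a model for $g_T$. In both cases we take $z=\str(z_0)$, and apply Proposition~\ref{path:prop} and~\eqref{str:eq}.
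\end{proof}

\section{The invariant $\FV_\Z$ on surfaces}\label{surf:sec}
We keep the conventions of the previous section. Every $\cT(\Sigma)$ contains a point of systole greater than $1$, for example a cover of the Bolza surface.

\begin{proof}[Proof of Theorem~\ref{surf:thm}]
Since $\ent_\pi=\ent$, the first inequality follows from Corollary~\ref{special:cor}. The second one is immediate. For the third one, take $X$ with $\sys(X)>1$ and apply Corollary~\ref{upper:cor} to $\phi^m$. By~\eqref{fekete:eq},
\[
\FV_\Z(\phi)\leq C|\chi|\lim_{m\to\infty}\frac{1+d_T(X,\phi^mX)}{m}\leq C|\chi|\ent(\phi)\ .
\]

It remains to prove optimality. Fix a pseudo-Anosov homeomorphism $h$ of the surface $\Sigma_2$ of genus $2$, and a covering $\Sigma\to\Sigma_2$. Its degree is $|\chi|/2$. Some power $h^k$ lifts to $\Sigma$, and the class $\phi$ of the lift has entropy $k\ent(h)$. By~\eqref{known:eq} and the multiplicativity of the simplicial volume,
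\[
\FV_\Z(\phi)\geq\FV_\R(\phi)=\frac{k|\chi|}{2}\,\|\Sigma_2\rtimes_hS^1\|=\frac{\|\Sigma_2\rtimes_hS^1\|}{2\ent(h)}\,|\chi|\ent(\phi)\ .
\]
The coefficient is positive because $\Sigma_2\rtimes_hS^1$ is hyperbolic.

For the other bound, fix a homeomorphism $h'$ of the one-holed torus which is the identity on the boundary and acts on homology by a hyperbolic matrix. Fix also a relative integral fundamental cycle $c$. Then $h'_*c-c$ is an absolute $2$-cycle in the one-holed torus, so it bounds a chain $b$. Embed the one-holed torus in $\Sigma$, extend $h'$ by the identity, and extend $c$ to a fundamental cycle by a chain in the complementary subsurface. The entropy of the resulting class $\phi$ is positive and independent of $\Sigma$, while $\FV_\Z(\phi)\leq\|b\|_1$ by~\eqref{fekete:eq}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tori:thm}]
The first inequality follows from Theorem~\ref{surf:thm} and Lemma~\ref{torus:lemma}, and the second one is immediate. Let $X$ be a point on the axis of $f$, so that $d_T(X,fX)=\ent(f)$~\cite{Bers}. Applying $f$ changes the $X$-length of a curve by a factor at most $L^{1+\ent(f)}$. Since $f$ has no periodic curve, for every $\alpha$ one of the curves $f^i(\alpha)$ with $0\leq i\leq3|\chi|/2$ has length greater than $1$. Therefore
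\[
\log^+(1/\sys(X))\leq C|\chi|(1+\ent(f))\ .
\]
Corollary~\ref{upper:cor} and Lemma~\ref{torus:lemma} now give $\|\Sigma\rtimes_fS^1\|_\Z\leq C|\chi|^2(1+\ent(f))$. We conclude by Penner's inequality $\ent(f)\geq\log2/(6|\chi|)$~\cite{Penner}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{metric:thm}]
By~\eqref{basic:eq}, changing $z$, or changing $f$ within its class, alters the filling norms by a bounded amount. Changing $X$ alters $d_T(X,fX)$ by a bounded amount. So the upper bound follows from Corollary~\ref{upper:cor}.

For the lower bound, let $\gamma_1,\dots,\gamma_k$ be simple closed curves which fill $\Sigma$. Below, the constants $D_1,D_2$ do not depend on $f$. By compactness of the space of projective measured laminations, the functions $\sqrt{\Ext_X}$, $\ell_X$ and $\sum_ji(\cdot,\gamma_j)$ are comparable, and $i(\alpha,\beta)$ is bounded by a multiple of $\ell_X(\alpha)\ell_X(\beta)$. Here $\Ext$ is the extremal length and $i$ is the intersection number. So, for every simple closed curve $\alpha$,
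\[
\sqrt{\Ext_{fX}(\alpha)}\leq D_1\sum_ji(\alpha,f\gamma_j)\leq D_2\sqrt{\Ext_X(\alpha)}\,\sum_j\ell_X(f\gamma_j)\ .
\]
Kerckhoff's formula $d_T(X,X')=\frac12\log\sup_\alpha\Ext_{X'}(\alpha)/\Ext_X(\alpha)$ \cite{Ker} gives
\[
d_T(X,fX)\leq\log\Big(D_2\sum_j\ell_X(f\gamma_j)\Big)\ .
\]
Since $\ell_X$ is comparable to the stable word length, Proposition~\ref{length:prop} bounds the right-hand side by an affine function of $\|f_*z-z\|_{\fil,(\Q)}$, which is at most $\|f_*z-z\|_{\fil,\Z}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{charp:prop}]
Let $\tau_1,\tau_2$ be the Dehn twists about two curves which fill $\Sigma$. By Thurston's construction~\cite{Thurston}, for $k\geq 1$ the class of $\tau_1^k\tau_2^{-k}$ contains a pseudo-Anosov homeomorphism $f_k$ with stretch factor at least $k^2$. So $\ent(f_k)\to\infty$, and $\|\Sigma\rtimes_{f_k}S^1\|_{(\Q)}\to\infty$ by Theorem~\ref{tori:thm}.

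Let $\tau$ be a Dehn twist supported in an annulus. Choose a singular fundamental cycle which consists of two triangles filling the annulus and of simplices outside its interior. Let $z\in K_2$ be its image under $v$, the two triangles giving a chain $Q_a(x,y)$. By~\eqref{twist:eq},
\[
\tau^k_*z-z=Q_a(x,a^{\pm k}y)-Q_a(x,y)\approx t_a(\pm k)\ .
\]
Write $\pm k=pk'+r$ with $0\leq r<p$. Using \eqref{twist:eq} at most $2p$ times, we can replace $t_a(\pm k)$ by $p\,t_a(k')+r\,t_a(1)$, which is zero modulo $p$. Hence $\tau_*^k\str(z)-\str(z)$ has a filling over $\F_p$ whose number of simplices is bounded independently of $k$. We apply this to $\tau_1$ and $\tau_2$, and conclude by \eqref{basic:eq} and Lemma~\ref{torus:lemma}.
\end{proof}

\end{document}
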